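# In the random graph $G(n,1/2)$: if $N\ge n$ pairs may be queried, then the largest clique that can be found has $\log_2(n\sqrt N)+O(\log\log n)$ vertices

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Feige, Gamarnik, Neeman, Rácz and Tetali [FGNRT] considered a searcher with unlimited computing power who may query $n^\delta$ pairs of vertices of $G(n,1/2)$, where $1\le\delta<2$. Each query may depend on the earlier answers. They asked for the supremum $\alpha(\delta)$ of those $\alpha$ for which a clique of size $\alpha\log_2n$ can be found. A greedy phase followed by exhaustive search gives

$(\alpha)$ $\quad\alpha(\delta)\ge 1+\delta/2$.

Upper bounds for a bounded number of rounds of queries are given in [FGNRT], [FF] and [CP]. With no restriction on the rounds, Alweiss, Ben Hamida, He and Moreira [ABHM] proved

$(\beta)$ $\quad\alpha(\delta)\le 1+\sqrt{1-(2-\delta)^2/2}$.

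For $\delta=1$ the two bounds are $1.5$ and $1.707\ldots$.

Conlon, Fox, Grinshpun and He [CFGH] met the same gap in online Ramsey theory. They proved

$(\gamma)$ $\quad\tilde r(m,m)\ge 2^{(2-\sqrt2)m-O(1)}$ and $f(K_m,p)\ge p^{-(2-\sqrt2)m+O(1)}$

(see the notation below). They conjectured that for a Painter who colours at random the true constant is $2/3$:

$(\gamma^+)$ $\quad\tilde r_{\rm rand}(m,m)=2^{(2/3+o(1))m}$ and $f(K_m,p)=p^{-2m/3+O(1)}$,

with a similar statement off the diagonal.

We show that equality holds in $(\alpha)$ for every $\delta$, and that $(\gamma^+)$ is true. The lower bound for the diagonal online Ramsey number thereby rises from $(1.5008\ldots)^m$ to $(1.5874\ldots)^m$. The earlier bounds above are the best known to me. They are quoted from memory, and the proofs do not use them.

The method comes from Shelah's proof [Sh] of Lynch's conjecture on first order sentences in $G(n,n^{-\alpha})$. There the exceptional part of the graph is gathered into a small kernel, outside which the graph is still random. The growth of the kernel is bounded by listing its steps and recording how each step meets the earlier ones. This makes the failure probability exponentially small.

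Lemma 3 makes such a count in a graph which is revealed adaptively. The resulting extension bounds hold over all sets of roots at once, even roots which the searcher selects much later. This allows us to count the vertices of a clique *backwards in time*, which is the source of the improvement. The martingale weights, and the idea of naming two vertices by a single query, come from [CFGH] and [FGNRT]. The use of a high moment is as in [JOR].

**Notation.** $[n]=\{1,\dots,n\}$, and $Y^{(2)}$ is the set of pairs from $Y$.

A strategy *finds* a clique if all its pairs have been queried and are edges. (A clique of size $m$ which is only guessed can be checked by $\binom m2$ further queries.)

$f(K_m,p)$ is the least $N$ such that $N$ queries can find $K_m$ with probability at least $1/2$ in the infinite random graph of edge probability $p$.

In the online Ramsey game, Builder draws edges one at a time on an infinite vertex set, and Painter immediately colours each of them red or blue. $\tilde r(m,b)$ is the least number of moves in which Builder can force a red $K_m$ or a blue $K_b$.

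$\tilde r(m,b;p)$ is the least number of moves in which he can get one of these with probability at least $1/2$, when the edges are red independently with probability $p$. We put $\tilde r_{\rm rand}(m,b)=\max_p\tilde r(m,b;p)$. Clearly $\tilde r(m,b)\ge\tilde r_{\rm rand}(m,b)$.

## §1

**1 Theorem.** 1) *Fix $p\in(0,1)$. There is $C=C(p)$ such that the following holds in $G(n,p)$ for large $n$ and $n/2\le N\le\binom n2$. Put $\lambda=\log_{1/p}(n\sqrt N)$.*

- (a) *Every strategy with at most $N$ queries has probability at most $2/n$ of finding a clique of size at least $\lambda+C\log\log n$.*
- (b) *Some strategy with at most $N$ queries finds a clique of size at least $\lambda-C\log\log n$ with probability $1-o(1)$.*

*In particular, $\alpha(\delta)=1+\delta/2$ for $1\le\delta<2$.*

2) $\tilde r(m,m)\ge\tilde r_{\rm rand}(m,m)=2^{2m/3+O(\log m)}$.

3) *For fixed $a\ge1$ and all small enough $p$,*
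$$p^{-2a}(\log(1/p))^{-9}\le f(K_{3a+1},p)\le O_a(p^{-2a}).$$
*Hence for fixed $m\ge4$ and $p\to0$,*
$$p^{-2\lfloor (m-1)/3\rfloor+o(1)}\le f(K_m,p)\le O_m\big(p^{-2\lceil (m-1)/3\rceil}\big).$$

4) *For fixed $m\ge4$ and $b\to\infty$,*
$$b^{2\lfloor (m-1)/3\rfloor-o(1)}\le\tilde r_{\rm rand}(m,b)\le O_m\big(b^{2\lceil (m-1)/3\rceil}\big).$$

All four parts rest on one inequality, Lemma 6, which is valid for all $n$, $N$ and $p$.

**2 Definition of the query context.**

(a) $G=G(n,p)$, where $n\ge2$ and $0<p<1$. A deterministic strategy queries exactly $N\ge1$ distinct pairs. For $0\le t\le N$, $\mathcal F_t$ is the $\sigma$-algebra generated by the first $t$ answers. "At time $t$" means after these answers. Query number $t+1$ is determined at time $t$.

(b) For a pair $e$, let $\eta_e=1/p$ if $e$ is an edge of $G$, and $\eta_e=0$ otherwise. For a set $E$ of pairs let
$$\eta(E)=\prod_{e\in E}\eta_e,\qquad \xi_t(E)=\mathbb E[\eta(E)\mid\mathcal F_t].$$
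So $\xi_t(E)$ is a product over $e\in E$. The factor of $e$ is $1$ if $e$ is unqueried at time $t$, and is $\eta_e$ otherwise.

(c) A *stream of width $\rho$* is a random sequence $E_1,E_2,\dots$ of bounded length, consisting of sets of at most $\rho$ pairs, together with stopping times $\tau_1\le\tau_2\le\cdots$. We put $\tau_i=\infty$ if there is no $i$-th term. Otherwise we require that $\tau_i\le N$, that $E_i$ is determined at time $\tau_i$, and that no pair of $E_i$ has been queried at time $\tau_i$.

*Remark.* Clause (a) loses no generality for upper bounds on the probability of success. We may condition on the coins of a randomized strategy, and we may add dummy queries. On an infinite vertex set, $N$ queries involve at most $2N$ vertices. Naming these in order of appearance, we may take $n=2N$.

We shall use repeatedly that, given the history up to a stopping time, the unqueried pairs are still independent, each being an edge with probability $p$.

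**3 Lemma.** *Let a stream of width $\rho$ be given, and let $q\ge1$ be an integer. Assume that the number $D>0$ satisfies*

$(*)$ *in every outcome, and for every set $\Gamma$ of at most $q\rho$ pairs,* $\ \sum_i p^{-|E_i\cap\Gamma|}\le D$.

*Then*
$$\operatorname{Prob}\Big(\text{for some }t,\ \sum_{i:\ \tau_i\le t}\xi_t(E_i)>2qD\Big)\le 2^{-q}.$$

*Proof.* All sums run over the terms which exist. Put $A_0=1$, and for $1\le j\le q$ put
$$A_j=\mathbb E\sum_{i_1\le\dots\le i_j}\ \prod_{l\le j}\eta(E_{i_l}).$$
We claim that $A_j\le DA_{j-1}$.

Fix the indices, and condition on the history up to the time $\tau_{i_j}<\infty$. Both $E_{i_j}$ and the *kernel* $\Gamma=\bigcup_{l<j}E_{i_l}$ are then known. The product $\prod_{l<j}\eta(E_{i_l})$ depends only on which pairs of $\Gamma$ are edges. Also
$$\eta(E_{i_j})\le p^{-|E_{i_j}\cap\Gamma|}\,\eta(E_{i_j}\setminus\Gamma).$$
The pairs of $E_{i_j}\setminus\Gamma$ are unqueried and lie outside the kernel. So the last factor has conditional mean $1$ and is conditionally independent of that product. Therefore
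$$\mathbb E\Big[1_{\tau_{i_j}<\infty}\prod_{l\le j}\eta(E_{i_l})\Big]\le\mathbb E\Big[1_{\tau_{i_j}<\infty}\,p^{-|E_{i_j}\cap\Gamma|}\prod_{l<j}\eta(E_{i_l})\Big].$$
Sum over $i_j$ inside the expectation, using $(*)$, and then sum over the other indices. This proves the claim.

Let $Z=\sum_i\eta(E_i)$. By the claim, $\mathbb EZ^q\le q!\,A_q\le(qD)^q$. For every $t$,
$$\sum_{i:\ \tau_i\le t}\xi_t(E_i)\le\mathbb E[Z\mid\mathcal F_t].$$
Doob's maximal inequality for the submartingale $\mathbb E[Z\mid\mathcal F_t]^q$ now bounds the probability in question by $\mathbb EZ^q/(2qD)^q\le2^{-q}$. $\square$

**4 Definition.** 1) Let $d=\lceil\sqrt N\rceil$. A vertex is *heavy* at time $t$ if it belongs to at least $d$ of the first $t$ queries.

2) At each time $t$ we *release* certain sets, called *units*, in the following order.

- (a) First we release $\{u\}$ for each vertex $u$ which has just become heavy, in increasing order of $u$.
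- (b) Then, if $t<N$ and neither vertex of query number $t+1$ is heavy, we release that pair.

What is released at time $t$ is determined at time $t$, and no unit is released twice. Moreover:

$\otimes_1$ at most $2\sqrt N$ singletons and at most $N$ pairs are released, and each vertex lies in at most $d\le2\sqrt N$ released pairs.

For the last assertion, note that a released pair containing $u$ is one of the first $d$ queries containing $u$.

3) For disjoint sets $U,S$ of vertices, let $E(U,S)$ be the set of pairs from $U\cup S$ which meet $U$. A unit $U$ is *fresh for $S$* if it is disjoint from $S$ and no pair of $E(U,S)$ has been queried at the time of its release.

4) Given $m$ with $2\le m\le n$, put
$$q=\lceil(m+3)\log_2n\rceil,\qquad K=16q^2m,\qquad g(s)=\max\{\sqrt N,\ p^{-s}\}.$$

**5 Lemma.** *Call a time $t$ regular if the following hold for every $S\subseteq[n]$ of size $s<m$:*

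- (a) $\sum_U\xi_t(E(U,S))\le Kg(s)$, *summing over the singletons released by time $t$ which are fresh for $S$;*
- (b) $\sum_U\xi_t(E(U,S))\le K^2g(s)g(s+1)$, *summing over the pairs released by time $t$ which are fresh for $S$;*
- (c) $\sum_{w\in[n]\setminus S}\xi_t(E(\{w\},S))\le K\max\{n,p^{-s}\}$.

*Then, with probability at least $1-1/n$, all times are regular.*

*Proof.* Fix $S$. Each of the three sums comes from a stream of width $\rho=2m$. In (a) and (b) the stopping times are the times of release. In (c) they are all $0$.

To check $(*)$, let $\Gamma$ have at most $q\rho$ pairs. Call a vertex *touched* if it belongs to a pair of $\Gamma$. At most $M=4qm$ vertices are touched. If $U$ has no touched vertex, then $E(U,S)\cap\Gamma=\emptyset$.

For (a), each set $E(U,S)$ has $s$ elements. By $\otimes_1$, the sum in $(*)$ is at most
$$2\sqrt N+Mp^{-s}\le2Mg(s).$$

For (c), in the same way, it is at most
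$$n+Mp^{-s}\le2M\max\{n,p^{-s}\}.$$

For (b), at most $2M\sqrt N$ released pairs have exactly one touched vertex. For each of these, $|E(U,S)\cap\Gamma|\le s$. At most $M^2$ released pairs have two touched vertices. For each of these, $|E(U,S)\cap\Gamma|\le2s+1$. So the sum in $(*)$ is at most
$$N+2M\sqrt N\,p^{-s}+M^2p^{-2s-1}\le(1+M)^2g(s)g(s+1)\le(2M)^2g(s)g(s+1).$$

Since $2q\cdot2M=K$, Lemma 3 shows that each inequality holds at all times, except with probability $2^{-q}$. There are at most $n^m$ sets $S$, and $3n^m2^{-q}\le1/n$. $\square$

*Remark.* The two terms of $g(s)$ correspond to the safe and the rigid extensions of Shelah and Spencer [ShSp]. If $p^{-s}\le\sqrt N$, then up to a power of $K$ the weighted count is at most the first moment bound. Otherwise a few vertices may be joined to all of $S$, each with weight $p^{-s}$, and up to a power of $K$ nothing worse happens.

**6 Lemma.** *Let $1\le k<m\le n$ and $h=\max\{n,\ p^{-(k-1)}\}$. The probability that the strategy finds $K_m$ is at most*
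$$\frac1n+(2K)^m\,p^{\binom m2}\max_{\ell\in\{k,k+1\}}\ h^{m-\ell}\prod_{s=0}^{\ell-1}g(s).$$

*Proof.* Fix a set $Y$ of $m$ vertices. Go through the units in order of release. Whenever a unit is contained in what is left of $Y$, remove it from $Y$. Then:

$\otimes_2$ if query number $t+1$ lies in $Y$, one of its vertices is removed at a time $\le t$.

[Why? Suppose that one of its vertices is heavy at time $t$. That vertex has been released as a singleton, so it was removed then or earlier. If neither vertex is heavy, the pair is released at time $t$. It is then removed, unless one of its vertices has already gone.]

It follows that:

$\otimes_3$ just before a unit is removed, no pair inside what is left of $Y$ has been queried.

Let $T=T(Y)$ be the time of the first removal which brings the number of removed vertices to at least $k$. Put $T=\infty$ if there is no such removal. This is a stopping time. If all pairs of $Y$ get queried, then by $\otimes_2$ at most one vertex of $Y$ is never removed. As $k\le m-1$, we then have $T<\infty$.

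Suppose that $T<\infty$. List the units removed up to and including that removal as $U_1,\dots,U_j$, in **reverse** order of removal. So $U_1$ is the last of them, and it is released at time $T$. Put
$$S_i=U_1\cup\dots\cup U_{i-1},\qquad S^*=U_2\cup\dots\cup U_j,\qquad W=Y\setminus(U_1\cup S^*).$$
Then $|S^*|\le k-1$, and $\ell=|U_1|+|S^*|$ is $k$ or $k+1$.

By $\otimes_3$, each $U_i$ is fresh for $S_i$, and no pair inside $U_1\cup W$ has been queried at time $T$. The other pairs of $Y$ are partitioned by the sets $E(U_i,S_i)$ for $i\ge2$ and $E(\{w\},S^*)$ for $w\in W$. Hence

$$\xi_T(Y^{(2)})=\prod_{i=2}^j\xi_T(E(U_i,S_i))\ \prod_{w\in W}\xi_T(E(\{w\},S^*)).\tag{$**$}$$

Let $\mathcal A_Y$ be the event that $T(Y)$ is finite and is a regular time. This event is determined by the history up to $T(Y)$. So
$$\operatorname{Prob}(\mathcal A_Y\text{ holds and }Y\text{ is a clique})=p^{\binom m2}\,\mathbb E\big[1_{\mathcal A_Y}\,\xi_{T(Y)}(Y^{(2)})\big].$$
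If the strategy finds the clique $Y$ and all times are regular, then $\mathcal A_Y$ holds. By Lemma 5, it therefore suffices to prove that in every outcome

$$\sum_Y1_{\mathcal A_Y}\,\xi_{T(Y)}(Y^{(2)})\le(2K)^m\max_{\ell\in\{k,k+1\}}h^{m-\ell}\prod_{s<\ell}g(s).\tag{$***$}$$

The set $Y$ is determined by $(U_1,\dots,U_j,W)$. The sequence $(|U_1|,\dots,|U_j|)$ consists of ones and twos and has sum $k$ or $k+1$. There are at most $2^{k+1}\le2^m$ such sequences. Fix one of them, and so also $\ell$.

Next fix $U_1$. By $\otimes_1$, the number of choices is at most $Kg(0)$ for a singleton, and at most $K^2g(0)g(1)$ for a pair. The choice of $U_1$ determines $T$, and only regular $T$ contribute. So we may sum $(**)$ using the inequalities of Lemma 5 at this one time.

For fixed $U_2,\dots,U_j$, the sum over $W$ is at most $(Kh)^{m-\ell}$, by (c) with $S=S^*$. Now sum over $U_j$, then over $U_{j-1}$, and so on down to $U_2$. When we sum over $U_i$, the set $S_i$ is fixed. Also $U_i$ has been released by time $T$ and is fresh for $S_i$. By (a) or (b), this sum contributes a factor of at most
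$$K^{|U_i|}\prod_{s=|S_i|}^{|S_i|+|U_i|-1}g(s).$$
The product of all these bounds is $K^mh^{m-\ell}\prod_{s<\ell}g(s)$. This gives $(***)$. $\square$

**Proof of Theorem 1, part (1).**

*Clause (a).* Put $\nu=\log_{1/p}n$ and $\beta=\log_{1/p}\sqrt N$, so that $\lambda=\nu+\beta$. For large $n$ we have $\nu/3\le\beta\le\nu$. Let $z=C'\log\log n$, where $C'=C'(p)$ is chosen below. Apply Lemma 6 with
$$k=\lfloor\nu\rfloor+1,\qquad m=\lceil\nu+\beta+z+3\rceil.$$
Then $h=n$. For large $n$ we also have $m\le3\nu\le9\beta$, and hence $K=O_p(\log^5n)$.

Let $\ell\in\{k,k+1\}$. The logarithm to base $1/p$ of $p^{\binom m2}h^{m-\ell}\prod_{s<\ell}g(s)$ is
$$\sum_{s<\ell}\max\{\beta,s\}+(m-\ell)\nu-\sum_{s<m}s\ =\ \sum_{s<\ell}\max\{\beta-s,0\}-\sum_{s=\ell}^{m-1}(s-\nu).$$
The first sum on the right is at most $\beta+\beta^2/2$. Since $\nu<\ell\le\nu+2$, the second sum is at least
$$\binom{m-\ell}2\ge\frac{(m-\ell-1)^2}2\ge\frac{(\beta+z)^2}2\ge\frac{\beta^2}2+\beta z.$$
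So the logarithm is at most $-\beta(z-1)$. The probability of finding $K_m$ is therefore at most
$$\frac1n+\big((2K)^9p^{z-1}\big)^\beta.$$
Choose $C'$ so that $(2K)^9p^{z-1}\le p^3$ for large $n$. The second term is then at most $p^{3\beta}\le1/n$, as required.

*Clause (b).* This is the known strategy behind $(\alpha)$, which we recall for completeness. We keep a *pool* of vertices. A *greedy step* takes one vertex out of the pool, queries it against the rest of the pool, and keeps only its neighbours. The vertices taken out form a clique which is joined to the whole pool. No pair inside the pool has been queried.

Start with a pool of $\lfloor(1-p)n/8\rfloor$ vertices, and make greedy steps while the pool has more than $\sqrt N$ vertices. By Chernoff's inequality, with probability $1-o(1)$ every step multiplies the size of the pool by $p(1+O(n^{-1/5}))$. In that case:

- there are $\nu-\beta+O(1)$ steps;
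- they use at most $n/4\le N/2$ queries;
- the final pool has size $\Theta(\sqrt N)$, and at most $\sqrt N$.

Now query all pairs in the final pool, which takes at most $N/2$ queries. For fixed $p$, the graph $G(x,p)$ has a clique of size $2\log_{1/p}x-O(\log\log x)$ with probability $1-o(1)$, by [BE]. In all we obtain a clique of size $(\nu-\beta)+2\beta-O(\log\log n)$. $\square$

**Proof of Theorem 1, part (2).** Let Painter use a fair coin. Let $N=\lfloor2^{2m/3}m^{-B}\rfloor$ for a large constant $B$, and let $n=2N$. For large $m$,
$$\log_2(n\sqrt N)+C\log\log n<m.$$
Each colour class is a random graph of density $1/2$, and Builder's moves are queries to it. By part (1)(a), he obtains a monochromatic $K_m$ within $N$ moves with probability at most $4/n<1/2$. Hence $\tilde r(m,m;1/2)>N$.

Conversely, for every $p$ one of the two colours has probability at least $1/2$. By ignoring some edges of that colour at random, Builder may treat its probability as exactly $1/2$. Part (1)(b), with $N=\lceil2^{2m/3}m^{B}\rceil$ and $n=2N$, then gives a $K_m$ of that colour with probability $1-o(1)$. $\square$

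**Proof of Theorem 1, part (3).** For the lower bound, apply Lemma 6 with
$$m=3a+1,\qquad k=2a,\qquad \theta=(\log(1/p))^{-9},\qquad N=\lfloor\theta p^{-2a}\rfloor,\qquad n=2N.$$
For small $p$ we have
$$g(s)\le p^{-\max\{a,s\}},\qquad h\le2\theta p^{-2a},\qquad K=O_a(\log^2(1/p)).$$
For both $\ell=2a$ and $\ell=2a+1$ we have $m-\ell\ge a$ and
$$\sum_{s<\ell}\max\{a,s\}+2a(m-\ell)=\frac{9a^2+3a}2=\binom m2.$$
So the powers of $p$ cancel. Since $m\le4a$, the probability of finding $K_m$ is at most
$$\frac1n+(2K)^{4a}(2\theta)^a=o(1).$$

The upper bound is due to [CFGH]. Start with a pool of $\lceil Ap^{-2a}\rceil$ vertices, where $A=A(a)$ is large, and make $a$ greedy steps. With probability $1-o(1)$ the pool then has size $x$ between $Ap^{-a}/2$ and $2Ap^{-a}$. Query all its pairs. The total number of queries is $O_a(p^{-2a})$.

The threshold for $K_{2a+1}$ in $G(x,p)$ is $p=x^{-1/a}$, by [ER]. So for large $A$ the pool contains $K_{2a+1}$ with probability at least $3/4$. Together with the $a$ greedy vertices this gives $K_{3a+1}$.

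The statement for general $m$ follows, because $f(K_m,p)$ is nondecreasing in $m$. $\square$

**Proof of Theorem 1, part (4).** For the lower bound let $p=4m(\ln b)/b$ and $a=\lfloor(m-1)/3\rfloor$, and take $N$ as in the proof of part (3). Then $N=b^{2a-o(1)}$, and a red $K_m$ is found with probability $o(1)$. Since $2N\le b^m$, the expected number of blue copies of $K_b$ on $2N$ vertices is at most
$$\big(2Ne^{-p(b-1)/2}\big)^b=o(1).$$

For the upper bound there are two cases.

*Case A: $p\ge1/b$.* Builder ignores red edges at random so as to make their probability $1/b$. He then finds a red $K_m$ by part (3).

*Case B: $p<1/b$.* Builder grows a blue clique by testing new vertices against it, one at a time. A test takes fewer than $b$ moves and succeeds with probability at least $(1-1/b)^b\ge1/4$. So the expected number of moves needed for a blue $K_b$ is at most $4b^2$. By Markov's inequality, $8b^2$ moves suffice with probability at least $1/2$. This is within the stated bound, as $m\ge4$. $\square$

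**Concluding Remarks.** 1) For fixed $m\equiv1\pmod3$, part (3) gives the exact exponent of $f(K_m,p)$. For the other two residues it gives the exponent only up to a bounded additive error. The exact values, for which [CFGH] also make a conjecture, are not determined here.

2) Part (2) settles the exponential growth rate for a Painter who colours independently. It does not determine the growth rate of $\tilde r(m,m)$ itself. It does show that a constant larger than $2/3$ would require a different kind of Painter.
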